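# Analyticity of the growth indicator, exponential mixing and local mixing for relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a Zariski dense relatively Anosov subgroup of a semisimple real algebraic group. We prove that its growth indicator is real analytic in the interior of the limit cone, with negative definite Hessian transverse to rays. We also prove exponential mixing of all its translation flows, orbit counting with a power saving, and local mixing with a complete asymptotic expansion. The main theorems hold for every Zariski dense transverse group, at every linear form with a critical gap at infinity. The proof realizes the weighted counting measure on an open sector of Γ as the Green function of a random walk with an exponential moment.

## 1. Introduction

### 1.1. Setting

Let $G$ be a connected semisimple real algebraic group, and let $\theta$ be a nonempty set of simple restricted roots, invariant under the opposition involution $\iota$. Put $V=\mathfrak a_\theta$ and $\mathcal F=G/P_\theta$, and let $\mathcal F^{(2)}$ be the set of transverse pairs. We write
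$$\kappa:G\to V,\qquad B:G\times\mathcal F\to V,\qquad \mathcal G:\mathcal F^{(2)}\to V$$
for the partial Cartan projection, the Iwasawa cocycle and the Gromov product. Formulas are given in §2.

Throughout, $\Gamma<G$ is a non-elementary **$\theta$-transverse** group. This means that every root in $\theta$ tends to infinity along the Cartan projections of $\Gamma$, and that the limit set $\Lambda\subset\mathcal F$ is infinite and consists of pairwise transverse flags. The group is **relatively $\theta$-Anosov** if its action on $\Lambda$ is geometrically finite. This includes the Anosov case. In rank one, every non-elementary discrete group is transverse.

Let $\mathcal L\subset V$ be the limit cone and $\psi_\Gamma$ the growth indicator, as in [KOZ]. For $\phi\in V^*$, let $\delta^\phi$ be the abscissa of convergence of $\sum_\gamma e^{-t\phi(\kappa(\gamma))}$. The **Manhattan hypersurface** is $\mathcal M=\{\phi:\delta^\phi=1\}$.

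We call $\phi\in\mathcal M$ an **SPR form** (strongly positively recurrent) if it is positive on $\mathcal L\setminus\{0\}$ and has a critical gap at infinity (§2.2). For relatively Anosov groups, every $\phi\in\mathcal M$ is an SPR form [CZZ2, We].

### 1.2. Previous results

*Anosov groups.* Analyticity of $\psi_\Gamma$ comes from work of Quint, Sambarino and Potrie–Sambarino; see [Sa1, PS]. Local mixing is due to Thirion, Sambarino [Sa2] and Chow–Sarkar [CS1]. A full expansion is proved in [GLW] under a Diophantine hypothesis. Exponential mixing is proved in [DMS] for projective Anosov groups, and in [CS2] outside an exceptional cone of parameters.

*Relatively Anosov groups.* In general, $\psi_\Gamma$ was known to be differentiable [CZZ2] and strictly concave, and $\mathcal M$ to be $C^1$. The last two results are due to Kim–Oh–Zimmer [KOZ] and Reyes–Wang [RW]. Mixing [KO, BCZZ] and counting for linear forms [CZZZ] were known without rates.

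Finer results were restricted to special families with a Markov coding, such as cusped Hitchin groups [BCKM]. Kim–Oh–Pan [KOP] recently proved local mixing, with a full expansion, for relatively Borel Anosov representations of *Fuchsian groups* satisfying a peripheral root-balance condition. They state exponential mixing as an expected result. Edwards–Lee–Oh [ELO] obtain local limit theorems and ball counting for transverse groups *assuming* local mixing.

*Transverse groups.* For an SPR form, Wen [We] proved finiteness of the Bowen–Margulis–Sullivan measure, and [KOZ] proved that $\mathcal M$ is locally $C^1$. In rank one, exponential mixing is known for geometrically finite groups, by Li–Pan [LP] and Khalil [Kh].

### 1.3. New results

**Theorem A (analyticity).** *Let $\phi$ be an SPR form. Near $\phi$, the function $\psi\mapsto\delta^\psi$ and the hypersurface $\mathcal M$ are real analytic. There is a unique $u\in V$ with $\phi(u)=1$ that is annihilated by $T_\phi\mathcal M$.*

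*If $\Gamma$ is Zariski dense, then $\mathcal M$ has definite second fundamental form at $\phi$, the function $\psi_\Gamma$ is finite and real analytic near $u$, and*
$$\psi_\Gamma(u+w)=1-\tfrac12I(w)+O(\|w\|^3)\qquad(w\in V_0:=\ker\phi)$$
*for a positive definite quadratic form $I$ on $V_0$.*

Put $q=(\dim V-1)/2$ and $\ell=\phi\circ\kappa$. Fix a Lebesgue measure $dw$ on $V_0$, and give $V=\mathbb Ru\oplus V_0$ the measure $dt\,dw$. Let $\mathcal N$ be the probability density on $V_0$ proportional to $e^{-I/2}$. We write
$$C(t,w)\simeq a\,t^{-q}\mathcal N(w)$$
if there are polynomials $a_j$ on $V_0$, with $a_0=a$ and $a_j(-w)=(-1)^ja_j(w)$, such that for every $N$
$$t^qC(t,w)=\mathcal N(w)\sum_{j<N}a_j(w)t^{-j/2}+O(t^{-N/2})$$
as $t\to\infty$, uniformly in $w\in V_0$. At $w=0$ only integer powers of $1/t$ occur.

Let $\mu$ and $\bar\mu$ be the Patterson–Sullivan probability measures of $\phi$ and $\phi\circ\iota$. The group $\Gamma$ acts on $\Lambda^{(2)}\times V$ by
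$$\gamma(y,x,v)=(\gamma y,\gamma x,v+B(\gamma,x)),$$
and on $\Lambda^{(2)}\times\mathbb R$ in the same way through $\phi\circ B$. Call the quotients $\Omega$ and $\Omega_\phi$. The measure $e^{\phi\mathcal G(y,x)}d\bar\mu(y)\,d\mu(x)\,dv$ induces the Bowen–Margulis–Sullivan measures $m$ and $m_\phi$ on them. Translation by $v$ in the last coordinate is denoted $a_v$.

A smooth (or Hölder) **test function** is a sum $f=\sum_\gamma\tilde f\circ\gamma$, where $\tilde f$ is smooth (or Hölder) with compact support in $\mathcal F^{(2)}\times V$, respectively $\mathcal F^{(2)}\times\mathbb R$. The quotient measures are normalized so that $f$ and $\tilde f$ have the same integral. Put $c_\phi=1/m_\phi(\Omega_\phi)$.

**Theorem B (mixing).** *Let $\Gamma$ be Zariski dense and let $\phi$ be an SPR form.*

1. *For Hölder test functions on $\Omega_\phi$,*
$$\int (f_1\circ a_t)\,f_2\,dm_\phi=c_\phi\,m_\phi(f_1)\,m_\phi(f_2)+O(e^{-\epsilon t}),$$
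*where $\epsilon>0$ depends only on $\Gamma$, $\phi$ and the Hölder exponent.*
2. *For smooth test functions on $\Omega$,*
$$\int (f_1\circ a_{tu+\sqrt t\,w})\,f_2\,dm\simeq c_\phi\,m(f_1)\,m(f_2)\,t^{-q}\mathcal N(w).$$

Let $\gamma^+,\gamma^-\in\mathcal F$ be the Cartan flags of $\gamma$ (§2.1).

**Theorem C (counting).** *Let $\Gamma$ be Zariski dense and let $\phi$ be an SPR form.*

1. *For some $\epsilon>0$,* $\ \#\{\gamma\in\Gamma:\ell(\gamma)\le t\}=c_\phi e^t+O(e^{(1-\epsilon)t})$.
2. *For $F\in C_c^\infty(\mathcal F^2\times V)$,*
$$\sum_{\gamma\in\Gamma} e^{-\ell(\gamma)}F\big(\gamma^-,\gamma^+,\kappa(\gamma)-tu-\sqrt t\,w\big)\simeq c_\phi\Big(\int F\,d\bar\mu\,d\mu\,dv\Big)t^{-q}\mathcal N(w).$$

**Corollary D.** *Let $\Gamma$ be any Zariski dense relatively $\theta$-Anosov group.*

1. *The hypersurface $\mathcal M$ is real analytic. The function $\psi_\Gamma$ is real analytic on $\operatorname{int}\mathcal L$, with negative definite Hessian transverse to rays.*
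2. *Theorems B and C hold for every $\phi\in\mathcal M$, and every ray in $\operatorname{int}\mathcal L$ contains the vector $u$ of some $\phi$.*
3. *For every Euclidean norm on $V$ there are $c,\delta>0$ with $\#\{\gamma:\|\kappa(\gamma)\|\le T\}\sim ce^{\delta T}$.*

In particular, this proves the exponential mixing expected in [KOP], removes the exceptional cone of [CS2], and verifies the hypothesis of [ELO] for these groups. Theorem B(1) also covers geometrically infinite SPR groups in rank one, with no lower bound on the critical exponent. We do not treat frame flows or observables with noncompact support.

### 1.4. Method

We cover $\Gamma$ by finitely many two-sided translates of one *free* submonoid (§3). The construction adapts the "nice sets" of one-dimensional dynamics [RL]. Free subsemigroups of almost full growth were constructed in [Ya, Sk]. The critical gap gives the generators an exponential tail (§4), in the spirit of Yang's growth tightness theorem [Ya].

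A cluster expansion then produces a random walk (§5). This idea comes from regeneration for Gibbs states [La] and Ornstein–Zernike theory [CIV]. Theorem A follows in §6.

In §7 we prove an estimate of Dolgopyat type [Do] for this walk. For split $G$, a more general estimate is due to J. Li [Li]. Our proof works for every $G$ and needs no doubling property. It uses cylinders in place of balls, as in [St], and a large deviation bound, as in [LPS]. Sections 8–10 deduce the remaining statements.

## 2. Preliminaries

### 2.1. Linear algebra

For $\alpha\in\theta$, let $E_\alpha$ be Tits' irreducible proximal representation. Its highest weight $\chi_\alpha$ is a multiple of the fundamental weight of $\alpha$. Every other weight is $\chi_\alpha-\alpha$ minus a nonnegative combination of simple roots. The $\chi_\alpha$ form a basis of $V^*$. Give $E_\alpha$ a Euclidean norm for which the maximal compact subgroup is orthogonal and the split torus is symmetric. See [BQ, Chapters 6 and 8].

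A flag $x$ determines unit vectors $v_x^\alpha\in E_\alpha$ and $l_x^\alpha\in E_\alpha^*$, up to sign. We often omit the superscript. A pair $(y,x)$ is transverse exactly when $l_y(v_x)\neq0$ for every $\alpha$. In $E_\alpha$,
$$\chi_\alpha\kappa(g)=\log\|g\|,\qquad \chi_\alpha B(g,x)=\log\|gv_x\|,$$
$$\chi_\alpha\iota B(g,y)=\log\|l_y\circ g^{-1}\|,\qquad \chi_\alpha\mathcal G(y,x)=-\log|l_y(v_x)|.$$
Put
$$d_\alpha(x,x')=\|v_x\wedge v_{x'}\|,\qquad \rho_\alpha(g)=\|\wedge^2g\|/\|g\|^2,$$
and let $d=\max_\alpha d_\alpha$ and $\rho=\max_\alpha\rho_\alpha$. The metric $d$ is bi-Lipschitz to a Riemannian metric on $\mathcal F$.

For a Cartan decomposition $g=kak'$, put $g^+=kP_\theta$ and $g^-=k'^{-1}w_0P_\theta$, where $w_0$ is the longest Weyl element. Inversion exchanges these flags and preserves $\rho$. In $E_\alpha$,
$$g/\|g\|=\pm\,v_{g^+}\otimes l_{g^-}+O(\rho_\alpha(g)).$$
Consequently, if $(g^-,x)$ and $(g^-,x')$ lie in a fixed compact subset of $\mathcal F^{(2)}$, then
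$$d(gx,g^+)\ll\rho(g),\qquad B(g,x)=\kappa(g)-\mathcal G(g^-,x)+O(\rho(g)),\tag{2.1}$$
$$d_\alpha(gx,gx')\ll\rho_\alpha(g)\,d_\alpha(x,x'),\qquad|\chi_\alpha B(g,x)-\chi_\alpha B(g,x')|\ll d_\alpha(x,x').\tag{2.2}$$
Also, for fixed $g,h\in G$, up to errors $O(\rho(\gamma))$,
$$(g\gamma h^{-1})^+\approx g\gamma^+,\quad(g\gamma h^{-1})^-\approx h\gamma^-,\quad\kappa(g\gamma h^{-1})\approx\kappa(\gamma)+B(g,\gamma^+)+\iota B(h,\gamma^-).\tag{2.3}$$

As $\gamma\to\infty$ in $\Gamma$, we have $\rho(\gamma)\to0$ and $d(\gamma^\pm,\Lambda)\to0$. So, for all but finitely many $\gamma$, (2.1) and (2.2) apply to all points of $\Lambda$ at a definite distance from $\gamma^-$.

The action on $\Lambda$ is a minimal convergence action, and $\Lambda$ is perfect [CZZ1]. By (2.3) and minimality, the pairs $(\gamma^-,\gamma^+)$ accumulate at every point of $\Lambda^2$.

### 2.2. The critical gap

A **clock** is a continuous cocycle $\sigma:\Gamma\times\Lambda\to\mathbb R$ such that $\sigma(\gamma_n,x_n)\to+\infty$ whenever $\gamma_n\to\infty$ and $\inf_n d(x_n,\gamma_n^-)>0$. If $\phi$ is positive on $\mathcal L\setminus\{0\}$, then $\ell\ge c\|\kappa\|-C$ on $\Gamma$ for some $c>0$, so $\phi\circ B$ is a clock.

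**Lemma 2.1.** *Let $C\subset\Lambda^{(2)}$ be compact. There is $\tau>0$ such that, for all but finitely many $\gamma$, each $(y,x)\in C\cap\gamma C$ satisfies one of the following.*

- $(+)$ *$d(y,\gamma^+)\geq\tau$ and $d(\gamma^{-1}x,\gamma^-)\ge\tau$.*
- $(-)$ *The same holds with $x$ and $y$ exchanged.*

*For every clock, $\sigma(\gamma,\gamma^{-1}x)\to\pm\infty$ in case $(\pm)$, uniformly as $\gamma\to\infty$.*

*Proof.* Choose $\tau$ so that $d(y,x)\ge2\tau$ on $C$. One of the two points, say $y$, is at distance at least $\tau$ from $\gamma^+$. By (2.1), $\gamma^{-1}y$ is close to $\gamma^-$, so $d(\gamma^{-1}x,\gamma^-)\ge\tau$. The last assertion follows from the definition of a clock and the identity $\sigma(\gamma,\gamma^{-1}x)=-\sigma(\gamma^{-1},x)$. ∎

Thus a clock defines a proper action of $\Gamma$ on $\Lambda^{(2)}\times\mathbb R$, commuting with the translation flow. For a compact subset $K$ of this space, let $\Gamma_K$ be the set of $\gamma$ such that some forward flow segment from $K$ to $\gamma K$ meets $\Gamma K$ only inside $K\cup\gamma K$.

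A form $\phi\in\mathcal M$ has a **critical gap at infinity** if, for some clock, there are arbitrarily large compact sets $K$ such that
$$\sum_{\gamma\in\Gamma_K}e^{-t\ell(\gamma)}<\infty\quad\text{for some }t<1.\tag{2.4}$$
The condition in [KOZ] implies this one, with the Busemann cocycle of a Hilbert metric as the clock; see [KOZ, §4.3 and Appendix A].

### 2.3. Quoted results

- **(Q1)** [CZZ1, KOW] If $\delta^\phi=1$, there is a probability measure $\mu$ on $\Lambda$ with $\mu(\gamma E)=\int_Ee^{-\phi B(\gamma,x)}d\mu(x)$ for all $\gamma$ and all Borel $E$. It is unique if $\sum_\gamma e^{-\ell(\gamma)}=\infty$.
- **(Q2)** [Q, KOW] For Zariski dense $\Gamma$, the function $\psi_\Gamma$ is concave, homogeneous and upper semicontinuous. A form $\psi$ positive on $\mathcal L\setminus\{0\}$ lies in $\mathcal Q:=\{\psi:\psi\ge\psi_\Gamma\}$ exactly when $\delta^\psi\le1$.
- **(Q3)** [CZZ2, We]; see [KOZ, §§1.2–1.3]. For Zariski dense relatively Anosov $\Gamma$, we have $\partial\mathcal Q=\mathcal M$, and every point of $\mathcal M$ is an SPR form.
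- **(Q4)** (Benoist; see [BQ, Chapter 7].) The Jordan projections of a Zariski dense subsemigroup of $G$ generate a dense subgroup of $\mathfrak a$.

**Convention.** We assume that $\Gamma$ acts faithfully on $\Lambda$. This loses nothing. The kernel $\Gamma_0$ is finite, so all cocycles vanish on it. On each coset of $\Gamma_0$, the vector $\kappa$ varies by $O(1)$ and the Cartan flags vary by $o(1)$. Sections 3–5 and the first part of Theorem A use nothing finer, so they apply to $\Gamma/\Gamma_0$. If $\Gamma$ is Zariski dense, then $\Gamma_0$ is central and we pass to $G/\Gamma_0$.

## 3. A free monoid that covers the group

Fix a clock $\sigma$ and a form $\phi$ positive on $\mathcal L\setminus\{0\}$. No gap is needed in this section. Put $\lambda=1/100$.

Some point of $\Lambda$ has trivial stabilizer. To see this, suppose $\gamma$ fixes a nonempty open set $O$ pointwise. Choose $h_n\to\infty$ with $h_n^+$ converging to a point of $O$ and $h_n^-\to\zeta$. Then $h_n^{-1}\gamma h_n$ eventually fixes any given point other than $\zeta$. Stabilizers of triples are finite, so a subsequence is constant, and it acts trivially. Hence $\gamma=1$. The claim now follows from Baire's theorem.

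Fix $(x^-,x^+)\in\Lambda^{(2)}$ such that $x^+$ has trivial stabilizer. For $r>0$, let $D_k^\pm$ be the open ball in $\Lambda$ of radius $kr$ about $x^\pm$.

**Theorem 3.1.** *For all small $r$, there are open sets $D_1^\pm\subset U^\pm\subset D_2^\pm$ and a submonoid $S\subset\Gamma$ with the following properties. Put $X=\overline{U^+}$ and $Y=\overline{U^-}$.*

(a) *$S$ is free on a set $\mathcal A$. Each $s\in S$ satisfies $sU^+\subset U^+$ and $s^{-1}U^-\subset U^-$. The sets $aU^+$, for $a\in\mathcal A$, are disjoint.*

(b) *If $\gamma(U^-\times U^+)$ meets $U^-\times U^+$, then $\gamma\in S\cup S^{-1}$.*

(c) *If $\gamma_n\to\infty$ and $(\gamma_n^-,\gamma_n^+)$ converges to a point of $U^-\times U^+$, then $\gamma_n\in S$ eventually. The group $\Gamma$ is a finite union of sets $gSh^{-1}$.*

(d) *For $s\in S\setminus\{1\}$, $x\in X$ and $y\in Y$, the pairs $(s^-,x)$ and $(y,s^+)$ lie in a compact subset of $\mathcal F^{(2)}$ independent of $r$. Moreover $\sigma(s,x)\ge1$ and $\phi B(s,x)\ge1$. The maps $s|_X$ and $s^{-1}|_Y$ are $\lambda^{|s|}$-Lipschitz for every $d_\alpha$, where $|s|$ is the word length.*

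*Proof.* **Step 1: returns.** Call $\gamma\ne1$ a *return* if $\gamma D_3^\pm\cap D_3^\pm\ne\emptyset$ for both signs. Call $\gamma$ *forward* if:

- $\gamma|_{D_3^+}$ and $\gamma^{-1}|_{D_3^-}$ are $\lambda$-Lipschitz for every $d_\alpha$;
- $\sigma(\gamma,\cdot)\ge1$ on $D_3^+$ and $\sigma(\gamma^{-1},\cdot)\ge1$ on $D_3^-$.

By the cocycle identity, a return and its inverse cannot both be forward.

Since $x^+$ has trivial stabilizer, any given finite set contains no return once $r$ is small. Apply Lemma 2.1 to the product of the closed balls of radius $d(x^-,x^+)/10$ about $x^-$ and $x^+$. For small $r$, every return, after inversion if necessary, satisfies $d(\gamma^\pm,x^\pm)\le d(x^-,x^+)/5$. By (2.2) and the definition of a clock, it is then forward.

So every return is forward or has a forward inverse. For small $r$, forward returns also satisfy the transversality and positivity assertions of (d).

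**Step 2: chains.** Let $T$ consist of $1$ and all forward $g$ with $gD_3^+\subset D_3^+$ and $g^{-1}D_3^-\subset D_3^-$. This is a monoid. Make it a graph by joining $g$ and $h$ when $gD_1^+\cap hD_1^+\neq\emptyset$.

Define the *height* of $g\in T$ to be $\sigma(g^{-1},x^-)$. If $g,h\in T$ and $g^{-1}h$ is forward, then
$$\sigma(h^{-1},x^-)=\sigma(h^{-1}g,g^{-1}x^-)+\sigma(g^{-1},x^-)>\sigma(g^{-1},x^-).$$
In particular, $1$ has the least height.

*Claim.* If $\mathcal C\subset T$ is finite and connected, and $g\in\mathcal C$ has least height, then $\mathcal CD_1^+\subset gD_2^+$.

We use induction on $\#\mathcal C$. Let $\mathcal C'$ be a component of $\mathcal C\setminus\{g\}$, and let $h\in\mathcal C'$ have least height. By induction $\mathcal C'D_1^+\subset hD_2^+$, so $hD_2^+$ meets $gD_1^+$. Also $x^-\in gD_3^-\cap hD_3^-$. Thus $g^{-1}h$ is a return, and comparing heights shows that it is forward. The set $g^{-1}hD_2^+$ has diameter at most $4\lambda r$ and meets $D_1^+$, so it lies in $D_2^+$. This proves the claim.

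Let $\mathcal C^+$ be the component of $1$ in $T$, and put $U^+=\mathcal C^+D_1^+$. The claim gives $D_1^+\subset U^+\subset D_2^+$. Define $U^-$ in the same way from $T^{-1}$ and $D_1^-$.

**Step 3: the monoid.** Let $S$ consist of $1$ and all forward $\gamma$ with $\gamma U^\pm\cap U^\pm\ne\emptyset$ for both signs. Step 1 gives (b).

Let $s\in S\setminus\{1\}$. The set $sD_3^+$ has diameter less than $r$ and meets $D_2^+$, so it lies in $D_3^+$. Likewise $s^{-1}D_3^-\subset D_3^-$, so $s\in T$. Therefore $s\mathcal C^+$ is a connected subset of $T$. It meets or is adjacent to $\mathcal C^+$, so it lies in $\mathcal C^+$. Hence $sU^+\subset U^+$, and symmetrically $s^{-1}U^-\subset U^-$. It follows that $S$ is a monoid.

Let $\mathcal A$ be the set of nontrivial elements of $S$ that are not products of two nontrivial elements. A product $s$ of $n$ nontrivial elements has $\sigma(s,x^+)\ge n$, so $\mathcal A$ generates $S$.

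Suppose $aU^+$ meets $a'U^+$, where $a,a'\in\mathcal A$. Both $aU^-$ and $a'U^-$ contain $U^-$, so (b) gives $a^{-1}a'\in S\cup S^{-1}$. This forces $a=a'$. Hence $sU^+$ determines the first letter of $s$, and $S$ is free. This proves (a) and (d).

A sequence as in (c) eventually consists of forward elements with $\gamma_nx^+\in U^+$ and $\gamma_n^{-1}x^-\in U^-$. So it eventually lies in $S$. By minimality, finitely many sets $hU^-\times gU^+$ cover $\Lambda^2$. By (2.3) and compactness, the corresponding sets $gSh^{-1}$ cover all but finitely many elements of $\Gamma$. Finitely many further translates cover the rest. ∎

By (d), the estimates (2.1) and (2.2) hold uniformly on $S\times X$, with constants independent of $r$. In particular,
$$B(s,x)=\kappa(s)+O(1),\qquad\kappa(ss')=\kappa(s)+\kappa(s')+O(1)\qquad(s,s'\in S,\ x\in X).\tag{3.1}$$
We now fix $r$ so small that
$$|\phi B(s,s'x)-\phi B(s,s'x')|<\lambda^{|s'|+1}\qquad(s,s'\in S,\ x,x'\in X).\tag{3.2}$$

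## 4. The generators have an exponential tail

From now on $\phi$ is an SPR form, and $\sigma$ is a clock for which (2.4) holds. The measure $\mu$ of (Q1) has full support in $\Lambda$, so $\mu(sU^+)\asymp e^{-\ell(s)}$. The sets $sU^+$ with $|s|=n$ are disjoint. Hence
$$\sum_{|s|=n}e^{-\ell(s)}\ll1.\tag{4.1}$$

**Proposition 4.1.** *For some $t<1$, $\sum_{a\in\mathcal A}e^{-t\ell(a)}<\infty$.*

*Proof.* Put $\Sigma=U^-\times U^+\times\{0\}$, and choose a compact $K\supset\Sigma$ satisfying (2.4). Call a forward flow segment *avoiding* if its interior misses $\Gamma\Sigma$. Let $\mathcal B$ be the set of $\gamma$ for which there is an avoiding segment from $K$ to $\gamma K$.

**Step 1: $\mathcal A\subset\mathcal B$.** For $a\in\mathcal A$, the segment $(x^-,ax^+,t)$, $0\le t\le\sigma(a,x^+)$, joins $\Sigma$ to $a\Sigma$. Suppose it meets $g\Sigma$ at an interior time $t$. By Theorem 3.1(b), both $g$ and $g^{-1}a$ lie in $S\cup S^{-1}$. The numbers
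$$\sigma(g,g^{-1}ax^+)=t,\qquad \sigma(g^{-1}a,x^+)=\sigma(a,x^+)-t$$
are positive, so both elements lie in $S\setminus\{1\}$. This contradicts $a\in\mathcal A$.

**Step 2: $\sum_{\mathcal B}e^{-\ell}<\infty$.** By Theorem 3.1(c), there is $w\in S\setminus\{1\}$ with $wX\subset U^+$ and $w^{-1}Y\subset U^-$. Fix $g,h\in\Gamma$. We claim that there is $n_0$ such that, if $gsh^{-1}\in\mathcal B$, then every occurrence of the word $ww$ in $s$ is within $n_0$ letters of an end of $s$.

Otherwise there are elements $\gamma_k=gs_ks_k'h^{-1}\in\mathcal B$ with $|s_k|,|s_k'|\to\infty$, where $s_k$ ends with $w$ and $s_k'$ begins with $w$. Let $(y_k,x_k)$ be the endpoints of the flow line carrying an avoiding segment for $\gamma_k$. The duration of the segment is $\sigma(\gamma_k,\gamma_k^{-1}x_k)+O(1)$ and is nonnegative. So case $(+)$ of Lemma 2.1 holds for large $k$.

By (2.1) and (2.3), $d(\gamma_k^-,h(s_k')^-)\to0$ and $d(\gamma_k^+,gs_k^+)\to0$. Therefore $x_k':=h^{-1}\gamma_k^{-1}x_k$ stays away from $(s_k')^-$, and $g^{-1}y_k$ stays away from $s_k^+$. It follows that
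$$(gs_k)^{-1}(y_k,x_k)=(s_k^{-1}g^{-1}y_k,\ s_k'x_k')$$
is at distance $o(1)$ from $(s_k^{-1}x^-,s_k'x^+)\in w^{-1}Y\times wX$. So it lies in $U^-\times U^+$ for large $k$, and the flow line crosses $gs_k\Sigma$.

The crossing occurs a time $\sigma(gs_k,s_k'x_k')+O(1)$ after the start of the segment, and a time $\sigma(s_k',x_k')+O(1)$ before its end. Both times tend to $+\infty$. This contradicts avoidance and proves the claim.

By (3.1), $\mu(swwU^+)\ge c\,\mu(sU^+)$ for all $s\in S$, with $c\in(0,1)$ fixed. Apply this to successive blocks of $2|w|$ letters. The sets $sU^+$ with $|s|=n$ and $gsh^{-1}\in\mathcal B$ then have total measure $O((1-c)^{n/(2|w|)})$. Sum over $n$ and over the finitely many pairs $(g,h)$ of Theorem 3.1(c).

**Step 3: improving the exponent.** Suppose a forward segment with forward endpoint $x\in\Lambda$ goes from $gK$ to $hK$. Lemma 2.1 and (2.1) give
$$\kappa(g^{-1}h)=B(g^{-1},x)-B(h^{-1},x)+O(1).$$
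So there is $C=C(K)$ such that, whenever a flow line visits $g_0K,\dots,g_nK$ in this order,
$$\ell(g_0^{-1}g_n)\ge\sum_{i=1}^n\big(\ell(g_{i-1}^{-1}g_i)-C\big).\tag{4.2}$$

For $T>0$, let $\Phi_T$ be the finite set of $\gamma$ such that a segment of duration at most $T$ joins $K$ to $\gamma K$. Let $\mathcal E_T\subset\mathcal B$ be the set of elements given by an avoiding segment of some duration $T'\ge T$ that misses $\Gamma K$ at all times in $[T,T')$. Cutting at the last visit to $\Gamma K$ up to time $T$ shows that $\mathcal E_T\subset\Phi_T\Gamma_K$.

A given element lies in $\mathcal E_T$ only for bounded $T$. By Step 2, we can therefore fix $T$ with $e^C\sum_{\mathcal E_T}e^{-\ell}<1$. By (2.4) and dominated convergence,
$$e^C\sum_{\mathcal E_T}e^{-t\ell}<1\quad\text{for some }t\in(0,1).$$

Cut an avoiding segment at its first visit to $\Gamma K$ at a time $\ge T$, and repeat on the remainder. This writes each element of $\mathcal B$ as $e_1\cdots e_kf$ with $e_i\in\mathcal E_T$ and $f\in\Phi_T$. By (4.2), the sum $\sum_{\mathcal B}e^{-t\ell}$ is bounded by a convergent geometric series. ∎

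**Corollary 4.2.** *For every $\vartheta\in(0,1)$ there is $\epsilon>0$ such that*
$$\sum_{s\in S}\vartheta^{|s|}e^{-\ell(s)+\epsilon\|\kappa(s)\|}<\infty.$$

*Proof.* Proposition 4.1 and (3.1) give $\sum_{|s|=n}e^{-\ell(s)+\epsilon'\|\kappa(s)\|}\le C^n$ for some $\epsilon'>0$. By (4.1) and Hölder's inequality, the same sum with $\epsilon<\epsilon'$ is $O(C^{n\epsilon/\epsilon'})$. ∎

## 5. The counting measure is a Green function

**Theorem 5.1.** *There is a probability measure $p$ with support $S\setminus\{1\}$ such that $\sum_sp(s)e^{\epsilon\|\kappa(s)\|}<\infty$ for some $\epsilon>0$, and*
$$W(s):=\sum_{k\ge0}p^{*k}(s)=c_{|s|}\,e^{-\phi B(s,x^+)}\qquad(s\in S).$$
*Here $c_n=\exp\big(-\sum_{k\ge1}\min(k,n)\lambda^k\big)$, so $c_n=c_\infty(1+O(\lambda^n))$ with $c_\infty>0$.*

*Proof.* For a word $a_0\cdots a_k$ with $k\ge1$, put
$$J(a_0\cdots a_k)=\phi B(a_0,a_1\cdots a_{k-1}x^+)-\phi B(a_0,a_1\cdots a_kx^+).$$
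By (3.2), $|J|<\lambda^k$. Hence
$$\pi(a_0\cdots a_k):=e^{J(a_0\cdots a_k)+\lambda^k}-1\in(0,3\lambda^k).$$
For a letter $a$, put $\omega(a)=\exp(-\phi B(a,x^+)-\sum_{k\geq1}\lambda^k)$. For $s=a_1\cdots a_n$, the cocycle identity and telescoping give
$$c_ne^{-\phi B(s,x^+)}=\prod_i\omega(a_i)\prod_{i<j}\big(1+\pi(a_i\cdots a_j)\big).\tag{5.1}$$

For $n\ge1$, define
$$p(s)=\prod_i\omega(a_i)\sum_{\mathcal I}\ \prod_{[i,j]\in\mathcal I}\pi(a_i\cdots a_j)>0.$$
The sum is over the families $\mathcal I$ of intervals $[i,j]$, $1\le i<j\le n$, that cover every gap $(k,k+1)$ with $1\le k<n$. For $n=1$, only the empty family occurs.

Expand the last product in (5.1) as a sum over all families of intervals, and cut $s$ at the uncovered gaps. Since $S$ is free, this shows that (5.1) equals $\sum_kp^{*k}(s)$.

A covering family has total length at least $n-1$. Therefore
$$p(s)\le2^{1-n}\prod_i\omega(a_i)\prod_{i<j}\big(1+3(2\lambda)^{j-i}\big)\le2\,(2/3)^n\,W(s).$$
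Corollary 4.2 now gives the exponential moment.

It remains to show that $p$ has mass one. For $\vartheta<1$, (4.1) gives
$$\sum_k\Big(\sum_sp(s)\vartheta^{|s|}\Big)^k=\sum_sW(s)\vartheta^{|s|}<\infty.$$
So the mass is at most one. If it were smaller, we would have $\sum_sp(s)\sup_Xe^{\epsilon\phi B(s,\cdot)}<1$ for small $\epsilon>0$. Then $\sum_sW(s)e^{\epsilon\phi B(s,x^+)}$ would converge. By Theorem 3.1(c), this contradicts $\delta^\phi=1$. ∎

In particular $\sum_\gamma e^{-\ell(\gamma)}=\infty$. By (Q1) and the identity $\kappa(\gamma^{-1})=\iota\kappa(\gamma)$, both $\mu$ and $\bar\mu$ are unique.

## 6. Transfer operators and Theorem A

For $z\in V^*_{\mathbb C}$, define an operator on the Lipschitz functions on $X$ by
$$P_zf(x)=\sum_sp(s)e^{-zB(s,x)}f(sx).$$
The power $P_z^k$ is given by the same formula with $p^{*k}$. Choose $\epsilon_0>0$ such that $\sum_sp(s)\sup_Xe^{2\epsilon_0\|B(s,\cdot)\|}\le2$. For $\|\operatorname{Re}z\|\le\epsilon_0$, the family $P_z$ is holomorphic, and (2.2) gives
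$$\|P_z^k\|\ll(1+\|z\|)2^k.\tag{6.1}$$
For $\eta\in V^*$, it also gives
$$\operatorname{Lip}(P_{i\eta}^kf)\le\lambda^k\operatorname{Lip}(f)+C\|\eta\|\,\|f\|_\infty.\tag{6.2}$$

Since $P_01=1$, we get $P_0^kf=\nu(f)+O(\lambda^k\|f\|)$ in Lipschitz norm, where $\nu$ is the unique stationary probability measure on $X$. Analytic perturbation theory (see [HH]) gives, for small $z$,
$$P_z^k=e^{k\wp(z)}\Pi_z+N_z^k,\qquad\|N_z^k\|\ll2^{-k}\qquad(k\geq1).\tag{6.3}$$
Here $\wp$, $\Pi$ and $N$ are holomorphic in $z$, with $\wp(0)=0$ and $\Pi_0f=\nu(f)$. For real $z$, the standard mean and variance formulas read
$$d\wp_0(z)=-z(\mathbf m),\qquad \mathbf m:=\iint B(s,x)\,dp(s)\,d\nu(x),$$
$$d^2\wp_0(z,z)=\iint\big(zB(s,x)-z(\mathbf m)+h(sx)-h(x)\big)^2dp(s)\,d\nu(x).\tag{6.4}$$
In (6.4), $h$ is a Lipschitz solution of $h-P_0h=\int zB(s,\cdot)\,dp(s)-z(\mathbf m)$. Note that $\phi(\mathbf m)\ge1$.

**Lemma 6.1.** *If $\Gamma$ is Zariski dense, then $d^2\wp_0$ is positive definite, and $1-P_{i\eta}$ is invertible for every $\eta\in V^*\setminus\{0\}$.*

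*Proof.* By Theorem 3.1(c), $S$ is Zariski dense. Each $s\in S\setminus\{1\}$ has an attracting fixed point $x_s\in\operatorname{supp}\nu$. By (3.1), the vector $j(s):=B(s,x_s)$ equals $\lim\kappa(s^n)/n$, the partial Jordan projection. By (Q4), these vectors generate a dense subgroup of $V$.

If (6.4) vanishes, evaluating the integrand at $x_s$ gives $z(j(s))=z(\mathbf m)$ for all $s\neq1$. Comparing $s$ with $s^2$ gives $z(j(s))=0$. So $z=0$.

By (6.2) and Hennion's theorem [HH], $P_{i\eta}$ has essential spectral radius at most $\lambda$. So if $1-P_{i\eta}$ is not invertible, then $P_{i\eta}f=f$ for some $f\ne0$. Now $|f|\le P_0^k|f|\to\nu(|f|)$, so $|f|$ is a nonzero constant on $\operatorname{supp}\nu$. Equality in the triangle inequality gives $e^{-i\eta B(s,x)}f(sx)=f(x)$ there. Taking $x=x_s$ gives $\eta(j(s))\in2\pi\mathbb Z$ for all $s$. So $\eta=0$. ∎

**Proof of Theorem A.** Let $z$ be real and small. By Theorems 3.1(c) and 5.1,
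$$\sum_{\gamma\in\Gamma}e^{-(\phi+z)\kappa(\gamma)}\asymp\sum_{k\ge0}P_z^k1(x^+).\tag{6.5}$$
By (6.3), this is finite exactly when $\wp(z)<0$. So, for $\psi$ near $\phi$, the number $\delta^\psi$ is the solution $t$ near $1$ of $\wp(t\psi-\phi)=0$. Since $d\wp_0(\phi)<0$, the implicit function theorem gives the first part, with $u=\mathbf m/\phi(\mathbf m)$.

Write $z=\zeta\phi+\xi$ with $\xi(u)=0$, and identify such $\xi$ with forms on $V_0$. Near $0$, the zero set of $\wp$ is a holomorphic graph $\zeta=\Theta(\xi)$, where
$$\Theta(\xi)=\tfrac12Q(\xi)+O(\|\xi\|^3),\qquad Q(\xi)=d^2\wp_0(\xi,\xi)/\phi(\mathbf m).$$

Now let $\Gamma$ be Zariski dense. Then $Q$ is positive definite by Lemma 6.1. By (Q2), $\psi_\Gamma=\inf_{\psi\in\mathcal Q}\psi$, and near $\phi$ the convex set $\mathcal Q$ is $\{\phi+z:\zeta\ge\Theta(\xi)\}$. A local minimum of a linear function on a convex set is global. Hence, for small $w\in V_0$,
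$$\psi_\Gamma(u+w)=1+\min_{\xi\text{ near }0}\big(\Theta(\xi)+\xi(w)\big).$$
The minimum is nondegenerate, so it is analytic in $w$. It equals $-\frac12I(w)+O(\|w\|^3)$, where $I$ is the quadratic form dual to $Q$. Homogeneity completes the proof. ∎

Note that $e^{-Q/2}$ is the Fourier transform of $\mathcal N$. **From now on $\Gamma$ is Zariski dense.**

## 7. High frequencies

**Theorem 7.1.** *There are $\epsilon,C>0$ such that $1-P_z$ is invertible and $\|(1-P_z)^{-1}\|\le\|z\|^C$ whenever $\|\operatorname{Re}z\|\le\epsilon$ and $\|\operatorname{Im}z\|\ge C$.*

For $\eta=\sum_\alpha\eta_\alpha\chi_\alpha\in V^*$, put $d_\eta=\max_\alpha|\eta_\alpha|\,d_\alpha$. We write $\operatorname{diam}_\alpha$ and $\operatorname{diam}_\eta$ for diameters with respect to $d_\alpha$ and $d_\eta$.

### 7.1. Two consequences of Zariski density

The set $\Lambda$ is Zariski dense in $\mathcal F$. So are $U^+$ and $U^-$, since finitely many translates of each cover $\Lambda$.

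**Lemma 7.2.** *There is a finite set $\mathcal W\subset S\setminus\{1\}$ such that*
$$\operatorname{diam}_\alpha(sZ)\asymp\rho_\alpha(s),$$
*uniformly over $s\in S$, $\alpha\in\theta$, and all sets $Z\subset X$ that meet $wX$ for every $w\in\mathcal W$. In particular, $\rho(s)\ll\lambda^{|s|}$.*

*Proof.* The upper bound is (2.2). For the lower bound, choose finitely many points of $U^+$ whose vectors span every $E_\alpha$. By Theorem 3.1(c), for each of these points there is $w\in S$ with $wX$ in an arbitrarily small neighborhood of it. Let $\mathcal W$ consist of these elements.

Then points of $Z$ provide a basis $(v_i)$ of unit vectors of $E_\alpha$ whose determinant is bounded away from zero. Hence
$$\|\wedge^2s\|\ll\max_{i,j}\|sv_i\wedge sv_j\|\le\|s\|^2\operatorname{diam}_\alpha(sZ).\qquad∎$$

**Lemma 7.3.** *There is $c_1\in(0,1]$ with the following property. For every $\lambda_1>0$ there are $d_0>0$ and a finite set $\mathcal S\subset S\setminus\{1\}$ such that each element of $\mathcal S$ is $\lambda_1$-Lipschitz on $X$ for every $d_\alpha$, and*
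$$\max_{s,s'\in\mathcal S}\big|\eta\big(B(s,x')-B(s,x)-B(s',x')+B(s',x)\big)\big|\ge c_1d_\eta(x,x')$$
*for all $\eta\in V^*$ and all $x,x'\in X$ with $d(x,x')\le d_0$.*

*Proof.* Let $x\in X$, and let $e_\alpha\perp v_x^\alpha$ be vectors, not all zero. Consider the rational function
$$R_{x,e}(y)=\sum_{\alpha\in\theta}\frac{l_y(e_\alpha)}{l_y(v_x^\alpha)}.$$
We claim that it is not constant on $U^-$.

Suppose it is. By Zariski density, it is then constant on all flags transverse to $x$. Applying an element of the maximal compact subgroup, assume $x=P_\theta$. Let $\mathsf N$ be the maximal unipotent subgroup given by the positive roots, and take $y=n^{-1}w_0P_\theta$ with $n\in\mathsf N$. The summand of index $\alpha$ becomes $R_\alpha(n)=\langle v_x^\alpha,ne_\alpha\rangle$.

For a simple root $\alpha'\ne\alpha$, the form $\chi_\alpha-\alpha'$ is not a weight of $E_\alpha$. So $R_\alpha$ is left invariant under $\exp\mathfrak g_{\alpha'}$. Since $R_\alpha$ is a constant minus the other summands, it is left invariant under $\exp\mathfrak g_\alpha$ as well. The simple root spaces generate the Lie algebra of $\mathsf N$. Therefore $R_\alpha\equiv R_\alpha(1)=0$.

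Thus $l_y(e_\alpha)=0$ for all $y\in\mathcal F$, and irreducibility gives $e_\alpha=0$. This holds for every $\alpha$, a contradiction. The claim follows.

By compactness, there are $y_1,\dots,y_k\in U^-$ and $c_1\in(0,1]$ such that, for all $(x,e)$,
$$\max_{i,j}|R_{x,e}(y_i)-R_{x,e}(y_j)|\ge2c_1\max_\alpha\|e_\alpha\|.\tag{7.1}$$

For $x'$ near $x$, write $\mathbb Rv_{x'}^\alpha=\mathbb R(v_x^\alpha+e_\alpha)$ with $e_\alpha\perp v_x^\alpha$. Then $\|e_\alpha\|\ge d_\alpha(x,x')$. Uniformly in $s\in S\setminus\{1\}$,
$$\chi_\alpha\big(B(s,x')-B(s,x)\big)=\frac{\langle sv_x,se_\alpha\rangle}{\|sv_x\|^2}+O(\|e_\alpha\|^2)=\frac{l_{s^-}(e_\alpha)}{l_{s^-}(v_x)}+O\big(\rho(s)\|e_\alpha\|+\|e_\alpha\|^2\big).$$
By Theorem 3.1(c), choose $s_i\in S$ with $\rho(s_i)$ and $d(s_i^-,y_i)$ sufficiently small. Take $\mathcal S=\{s_1,\dots,s_k\}$ and $d_0$ small, and apply (7.1) to the vectors $\eta_\alpha e_\alpha$. ∎

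### 7.2. Cancellation

Let $\eta\in V^*$, with $b=\max_\alpha|\eta_\alpha|$ large. Write $T=P_{i\eta}$, $P=P_0$ and $\tau_s=\eta B(s,\cdot)$. By (2.2), there is $L\ge1$, independent of $\eta$, such that
$$|\tau_s(x)-\tau_s(x')|\le L\,d_\eta(x,x')\qquad(s\in S,\ x,x'\in X).$$
Fix $\mathcal S$ and $d_0$ from Lemma 7.3 with $\lambda_1=c_1/(128L)$. Put $r_1=1/(2L)$.

We use the metric $d_*=d_\eta+d/b$. For a Lipschitz function $f$ on $X$, define
$$\operatorname{lip}_f(x)=\sup_{x'\ne x}\frac{|f(x)-f(x')|}{d_*(x,x')},\qquad h_f=\max\Big(|f|,\frac{\operatorname{lip}_f}{4L}\Big).$$
The triangle inequality gives, pointwise,
$$\operatorname{lip}_{Tf}\le P\big(\lambda\operatorname{lip}_f+L|f|\big)\le2L\,Ph_f.\tag{7.2}$$
For $\beta\in(0,\frac12]$, put
$$Z_f=\{x\in X:|Tf(x)|^2>(1-\beta)P(h_f^2)(x)\}.$$
By (7.2) and the Cauchy–Schwarz inequality,
$$h_{Tf}^2\le(1-\beta1_{X\setminus Z_f})\,P(h_f^2).\tag{7.3}$$

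**Lemma 7.4.** *For every $\delta>0$ there is $\beta>0$ such that the following holds for all $f$ and all $\eta$ with $b\ge1/\delta$. If $x,x'\in Z_f$ satisfy $d(x,x')\le d_0$ and $d_\eta(x,x')\le r_1$, then $d_\eta(x,x')<\delta$.*

*Proof.* Let $x\in Z_f$ and $A=Tf(x)$, so $A\ne0$. The variance identity gives
$$\sum_sp(s)\Big(|e^{-i\tau_s(x)}f(sx)-A|^2+h_f(sx)^2-|f(sx)|^2\Big)=P(h_f^2)(x)-|A|^2\le2\beta|A|^2.$$
So, for small $\beta$ and all $s\in\mathcal S$,
$$e^{-i\tau_s(x)}f(sx)=A\big(1+O(\sqrt\beta)\big),\qquad h_f(sx)\le2|f(sx)|.\tag{7.4}$$
The implied constant depends only on $\min_{\mathcal S}p$. The same holds at $x'$, with $Tf(x')$ in place of $A$.

Suppose $D:=d_\eta(x,x')\in[\delta,r_1]$. Then $d_*(x,x')\le2D$, so
$$|f(sx')/f(sx)-1|\le16L\lambda_1D=c_1D/8\qquad(s\in\mathcal S).$$
Compare arguments in (7.4) for $s,s'\in\mathcal S$ at $x$ and at $x'$. The number
$$\tau_s(x')-\tau_s(x)-\tau_{s'}(x')+\tau_{s'}(x)$$
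is then within $c_1D/2+O(\sqrt\beta)$ of $2\pi\mathbb Z$. Its absolute value is at most $2LD\le1$. By Lemma 7.3, it is at least $c_1D$ for some pair $s,s'$. Hence $c_1\delta/2\le O(\sqrt\beta)$, which is false for small $\beta$. ∎

### 7.3. Cancellation occurs often

**Lemma 7.5.** *There is $c>0$ such that, for large $b$ and $n=\lceil\log b\rceil$,*
$$\int h_{T^nf}^2\,d\nu\ll e^{-cn}\sup h_f^2.$$

*Proof.* Let $g_1,g_2,\dots$ be independent with law $p$. The point $\xi_j=\lim_ig_{j+1}\cdots g_ix^+$ has law $\nu$, and $\xi_{j-1}=g_j\xi_j$. Put $Z_j=Z_{T^{j-1}f}$; these sets are not random. Iterating (7.3) gives
$$\int h_{T^nf}^2\,d\nu\le\sup h_f^2\cdot\mathbb E\prod_{j=1}^n(1-\beta1_{\xi_j\notin Z_j}).\tag{7.5}$$
We choose $\beta$ below.

Put $\Delta_{j,i}=\operatorname{diam}_\eta(g_{j+1}\cdots g_iX)$ and $M_i=1+\|\kappa(g_i)\|$. We have $\rho_\alpha(sg)\ge e^{-C\|\kappa(g)\|}\rho_\alpha(s)$. Together with contraction and Lemma 7.2, this gives
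$$\Delta_{j-1,i}\le\lambda\Delta_{j,i},\qquad\Delta_{j,i}\ge e^{-C_1M_i}\Delta_{j,i-1}.$$

For $1\le j\le n$, let $i(j)$ be the first $i\geq j$ with $\Delta_{j,i}\le r_1$. For large $b$, we have $j<i(j)\le2n$. If $i(j)=i$, then
$$r_1e^{-C_1M_i}\le\Delta_{j,i}\le r_1.\tag{7.6}$$
Hence at most $C_2M_i$ values of $j$ satisfy $i(j)=i$.

The variables $M_i$ have an exponential moment. By Chernoff's bound, we can fix $M$ so large that the event
$$\sum_{i\le2n}C_2M_i1_{M_i>M}>n/2$$
has probability at most $e^{-c'n}$, with $c'>0$.

Call $i\le2n$ *useful* if $M_i\le M$ and $i=i(j)$ for some $j$. This depends only on $g_1,\dots,g_i$. Outside the event above, there are at least $n/(2C_2M)$ useful indices.

Let $i$ be useful. Take the least $j$ with $i(j)=i$, and put $s=g_{j+1}\cdots g_i$. By Lemma 7.2 and (7.6), there is $\delta=\delta(M)>0$ such that any subset of $sX$ meeting every $swX$, $w\in\mathcal W$, has $d_\eta$-diameter greater than $\delta$. Take $\beta$ from Lemma 7.4 for this $\delta$.

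By (7.6), $\rho_\alpha(s)\ll1/b$ for some $\alpha$. So $s$ leaves every finite set as $b\to\infty$, and $sX$ has $d$-diameter at most $d_0$ for large $b$. Lemma 7.4 now gives $\operatorname{diam}_\eta(Z_j\cap sX)\le\delta$. Hence there is $w_i\in\mathcal W$, determined by $g_1,\dots,g_i$, with $sw_iX\cap Z_j=\emptyset$.

If $g_{i+1}=w_i$, then $\xi_j\notin Z_j$. Given $g_1,\dots,g_i$, this event has probability at least $p_0=\min_{\mathcal W}p$. By successive conditioning,
$$\mathbb E\prod_{i\text{ useful}}\frac{1-\beta1_{g_{i+1}=w_i}}{1-\beta p_0}\le1.$$
Distinct useful indices give distinct $j$. So the expectation in (7.5) is at most
$$e^{-c'n}+(1-\beta p_0)^{n/(2C_2M)}.\qquad∎$$

**Proof of Theorem 7.1.** Put $\|f\|_*=\sup h_f$. By (7.3), $\|T\|_*\le1$. If $\|f\|_*\le1$, then Lemma 7.5 gives, for some $c\in(0,1)$,
$$|T^{2n}f|\le P^n|T^nf|\le\nu(|T^nf|)+O(b\lambda^n)\ll b^{-c}.$$
Applying the first inequality of (7.2) another $n$ times gives $\|T^{3n}\|_*\ll b^{-c}$.

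The norm $\|\cdot\|_*$ and the Lipschitz norm agree up to factors $O(b)$. So there is $C_3$ such that, in Lipschitz norm and for large $b$,
$$\|P_{i\eta}^k\|\le1/b\qquad\text{for all }k\ge C_3\log b.$$

Take $k=\lceil2C_3\log b\rceil$ and a unit vector $a\in V^*$. The function $\zeta\mapsto\log\|P^k_{i\eta+\zeta a}\|$ is subharmonic on the disc $|\zeta|\le\epsilon_0$. By (6.1), it is at most $C_4\log b$ there. On the imaginary diameter it is at most $-\frac12\log b$.

The two-constants theorem on each half-disc gives $\|P^k_{i\eta+\zeta a}\|\le\frac12$ for $|\zeta|\le\epsilon$ and large $b$, with $\epsilon$ independent of $\eta$ and $a$. Finally, use (6.1) and
$$(1-P_z)^{-1}=(1-P_z^k)^{-1}\sum_{j<k}P_z^j.\qquad∎$$

## 8. Continuation of the Poincaré series

For $F\in C^2(\mathcal F^2)$, put
$$\mathcal Z(z,F)=\sum_{\gamma\in\Gamma}e^{-(\phi+z)\kappa(\gamma)}F(\gamma^-,\gamma^+).$$
We first take $\operatorname{Re}z$ to be a small positive multiple of $\phi$. Then the series converges absolutely. Since $\phi B\ge1$ on $(S\setminus\{1\})\times X$, the series $\sum_kP_z^k$ also converges, to $(1-P_z)^{-1}$.

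**Proposition 8.1.** *The function $\mathcal Z$ has a continuation with the following properties.*

(a) *For every neighborhood $\mathcal U$ of $0$ in $V^*$, there is $\epsilon>0$ such that $\mathcal Z(z,F)$ is holomorphic and $O((1+\|z\|)^C\|F\|_{C^2})$ on the set $\{\|\operatorname{Re}z\|\le\epsilon,\ \operatorname{Im}z\notin\mathcal U\}$.*

(b) *Near $z=0$,*
$$\mathcal Z(\zeta\phi+\xi,F)=\frac{A(\xi,F)}{\zeta-\Theta(\xi)}+A'(\zeta,\xi,F),$$
*where $A$ and $A'$ are holomorphic with values in the dual of $C^2$.*

(c) *$A(0,F)=c_*\int F\,d\bar\mu\,d\mu$ for a constant $c_*>0$.*

*Proof.* By Lemma 7.2, Corollary 4.2 and Theorem 3.1(c), there is $\epsilon_1\in(0,\epsilon_0)$ with
$$\sum_{\gamma\in\Gamma}\rho(\gamma)e^{-\ell(\gamma)+\epsilon_1\|\kappa(\gamma)\|}+\sum_{s\in S}\lambda^{|s|}e^{-\ell(s)+\epsilon_1\|\kappa(s)\|}<\infty.\tag{8.1}$$
Call a term *negligible* if it is linear in $F$, holomorphic on $\|\operatorname{Re}z\|<\epsilon_1$, and $O((1+\|z\|)\|F\|_{C^2})$ there.

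*Reduction to $S$.* Let $O\subset\mathcal F^2$ be the product of the open balls of radius $r/2$ about $x^-$ and $x^+$. Finitely many $\Gamma\times\Gamma$-translates of $O$ cover $\Lambda^2$. If $F$ vanishes near $\Lambda^2$, the series is a finite sum. So, by a smooth partition of unity, we may assume that $(y,x)\mapsto F(hy,gx)$ is supported in $O$, for fixed $g,h\in\Gamma$.

Substitute $g\gamma h^{-1}$ for $\gamma$. By (2.3) and (8.1), up to a negligible term,
$$\mathcal Z(z,F)=\mathcal Z(z,F_z),\qquad F_z(y,x):=F(hy,gx)\,e^{-(\phi+z)(B(g,x)+\iota B(h,y))}.\tag{8.2}$$
This identity does not use the support condition. With that condition, Theorem 3.1(c) shows that all but finitely many nonzero terms of $\mathcal Z(z,F_z)$ come from $S$.

For $s\in S\setminus\{1\}$, up to errors $O(\lambda^{|s|})$,
$$s^+\approx sx^+,\qquad s^-\approx s^{-1}x^-,\qquad\kappa(s)\approx B(s,x^+)+\mathcal G(s^-,x^+).$$
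Put $H(y,x)=c_\infty^{-1}F_z(y,x)e^{-(\phi+z)\mathcal G(y,x^+)}$, so that $\|H\|_{C^2}\ll(1+\|z\|)^2\|F\|_{C^2}$. By Theorem 5.1, up to a negligible term,
$$\mathcal Z(z,F)=\sum_{s\in S}W(s)e^{-zB(s,x^+)}H(s^{-1}x^-,sx^+).\tag{8.3}$$

*Reduction to the resolvent.* Let $s_k=g_k\cdots g_1$, with the $g_i$ independent of law $p$, and let $s_0=1$. Put $H_0=H(x^-,\cdot)$ and, for $k\ge1$,
$$H_k=H(s_k^{-1}x^-,\cdot)-H(s_{k-1}^{-1}x^-,\cdot).$$
Then $\|H_k\|_{\rm Lip}\ll\lambda^k\|H\|_{C^2}$. Write $H(s_n^{-1}x^-,\cdot)=\sum_{k\le n}H_k$, condition on $g_1,\dots,g_k$, and sum over $n\ge k$. The right side of (8.3) becomes
$$\sum_{k\ge0}\mathbb E\Big[e^{-zB(s_k,x^+)}\big((1-P_z)^{-1}H_k\big)(s_kx^+)\Big].$$
The $k$-th term is $O((2\lambda)^k\|(1-P_z)^{-1}\|\,\|H\|_{C^2})$. This continues $\mathcal Z$ to all $z$ with $\|\operatorname{Re}z\|<\epsilon_1$ for which $1-P_z$ is invertible.

Lemma 6.1 and Theorem 7.1 now give (a). Near $0$, (6.3) shows that $(1-P_z)^{-1}-\Pi_z/(1-e^{\wp(z)})$ is holomorphic. Also $1-e^{\wp(z)}$ is $\zeta-\Theta(\xi)$ times a nonvanishing holomorphic function. This gives (b).

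*The residue.* We have $A(0,F)=\lim_{t\downarrow0}t\,\mathcal Z(t\phi,F)$. So $A(0,\cdot)$ is a finite positive measure supported on $\Lambda^2$. It is nonzero by (6.3) and (6.5). By (8.2), it satisfies the transformation rule of $\bar\mu$ in the first variable and, separately, that of $\mu$ in the second. Uniqueness of $\bar\mu$ and $\mu$ gives (c). ∎

## 9. Counting and mixing

We prove Theorems C and B with $c_*$ in place of $c_\phi$, and then identify the constant.

### Proof of Theorem C(1)

Let $F$ be smooth and supported in a fixed compact subset of $\mathcal F^2\times\mathbb R$. Put $\hat F_\zeta=\int F(\cdot,\cdot,s)e^{\zeta s}ds$. For small $a>0$, Laplace inversion gives
$$\sum_\gamma e^{-\ell(\gamma)}F(\gamma^-,\gamma^+,\ell(\gamma)-t)=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=a}e^{\zeta t}\,\mathcal Z(\zeta\phi,\hat F_\zeta)\,d\zeta.$$
By Proposition 8.1, we can move the contour to $\operatorname{Re}\zeta=-\epsilon$, crossing only the simple pole at $0$. So, for some fixed $k$,
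$$\sum_\gamma e^{-\ell(\gamma)}F(\gamma^-,\gamma^+,\ell(\gamma)-t)=c_*\int F\,d\bar\mu\,d\mu\,ds+O(e^{-\epsilon t}\|F\|_{C^k}).\tag{9.1}$$

Approximate $e^s1_{(-1,0]}(s)$ from above and below by smooth functions, with $L^1$ error $O(h)$ and $C^k$ norm $O(h^{-k})$. Take $h=e^{-\epsilon t/(k+1)}$. Then
$$\#\{\gamma:t-1<\ell(\gamma)\le t\}=e^t\big(c_*(1-e^{-1})+O(h)\big).$$
Summing over unit intervals proves the claim. ∎

### Proof of Theorem C(2)

Put $v=tu+\sqrt t\,w$ and $\hat F_\eta=\int F(\cdot,\cdot,v')e^{i\eta(v')}dv'$. The sum to be estimated has finitely many terms. By Fourier inversion it equals
$$\lim_{a\downarrow0}\ (2\pi)^{-\dim V}\int_{V^*}e^{i\eta(v)}\,\mathcal Z(a\phi+i\eta,\hat F_\eta)\,d\eta.$$

Write $\eta=b\phi+\xi$. Choose $\epsilon_2>0$ so small that $\operatorname{Re}\Theta(i\xi)\le-c\|\xi\|^2$ for $\|\xi\|\le\epsilon_2$. Let $\chi$ be a smooth cutoff equal to $1$ near $0$, with sufficiently small support.

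Subtract $\chi$ times the polar term of Proposition 8.1(b). By Proposition 8.1(a) and Cauchy's estimates, what remains at $a=0$ is a Schwartz function of $\eta$. Since $\|v\|\gg t$, it contributes $O(t^{-N})$ for every $N$.

For the polar term, put
$$k(s,\xi)=\frac1{2\pi}\int e^{ibs}\chi(\eta)\,A(i\xi,\hat F_\eta)\,db.$$
This is a Schwartz function with compact support in $\xi$, and $\int k(s,0)\,ds=A(0,\hat F_0)$. Use the identity
$$\frac1{a+ib-\Theta(i\xi)}=\int_0^\infty e^{-(a+ib-\Theta(i\xi))\tau}d\tau.$$
Let $a\downarrow0$, put $s=t-\tau$ and $h=t^{-1/2}$, and rescale $\xi$ by $h$. The polar contribution becomes
$$t^{-q}(2\pi)^{-2q}\int e^{i\xi(w)}\int_{-\infty}^t k(s,h\xi)\exp\Big((1-sh^2)\frac{\Theta(ih\xi)}{h^2}\Big)\,ds\,d\xi.$$

The range $|s|>t/2$ contributes $O(t^{-N})$ for every $N$. On the range $|s|\le t/2$, $\|h\xi\|\le\epsilon_2$, apply Taylor's formula in $h$ to the inner integrand. It equals
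$$e^{-Q(\xi)/2}\sum_{j<N}h^jk_j(s,\xi)+O\big(h^N(1+|s|)^{-2}e^{-c'\|\xi\|^2}\big).$$
Here $k_0=k(s,0)$, and each $k_j$ is a polynomial in $\xi$ whose coefficients are Schwartz functions of $s$. The integrand is invariant under $(h,\xi)\mapsto(-h,-\xi)$, so $k_j$ has the parity of $j$.

Extend the integrals of these terms to all $(s,\xi)$, at a cost $O(h^N)$. Since $e^{-Q/2}$ is the Fourier transform of $\mathcal N$, we obtain the expansion, with
$$a_0=A(0,\hat F_0)=c_*\int F\,d\bar\mu\,d\mu\,dv.$$
All errors are uniform in $w$. ∎

### Proof of Theorem B

We unfold the correlation, as in Roblin's comparison of mixing and counting [Ro]. For smooth test functions on $\Omega$, we have $\int(f_1\circ a_v)f_2\,dm=\sum_\gamma I_\gamma$, where
$$I_\gamma=\int\tilde f_1\big(\gamma^{-1}y,x,b+v-B(\gamma,x)\big)\,\tilde f_2(y,\gamma x,b)\,e^{\phi(\mathcal G(y,\gamma x)-B(\gamma,x))}\,d\bar\mu(y)\,d\mu(x)\,db.$$
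Define $F\in C_c^\infty(\mathcal F^2\times V)$ by
$$F(y',x',v')=\int\tilde f_1\big(y',x,b-v'+\mathcal G(y',x)\big)\,\tilde f_2(y,x',b)\,e^{\phi(\mathcal G(y',x)+\mathcal G(y,x'))}\,d\bar\mu(y)\,d\mu(x)\,db.$$
By Fubini's theorem, $\int F\,d\bar\mu\,d\mu\,dv'=m(f_1)\,m(f_2)$.

Compare $I_\gamma$ with $e^{-\ell(\gamma)}F(\gamma^-,\gamma^+,\kappa(\gamma)-v)$ when $t=\phi(v)$ is large. Wherever either integrand is nonzero, the pairs $(\gamma^-,x)$ and $(y,\gamma^+)$ lie in a fixed compact subset of $\mathcal F^{(2)}$. For the second integrand this follows from the supports of the $\tilde f_i$. For the first it follows from Lemma 2.1, because $\phi B(\gamma,x)=t+O(1)$ forces case $(+)$. In both cases $\ell(\gamma)=t+O(1)$.

By (2.1), applied to $\gamma$ and $\gamma^{-1}$, the two quantities differ by $O(\rho(\gamma)e^{-\ell(\gamma)})$. Summing with (8.1) gives
$$\int(f_1\circ a_v)f_2\,dm=\sum_\gamma e^{-\ell(\gamma)}F(\gamma^-,\gamma^+,\kappa(\gamma)-v)+O\big(e^{-\epsilon t}\|\tilde f_1\|_{C^1}\|\tilde f_2\|_{C^1}\big).$$
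So Theorem C(2) gives Theorem B(2).

The same computation works on $\Omega_\phi$, with $\phi$ applied in the last coordinate. Together with (9.1), it gives Theorem B(1) for smooth functions, with error $O(e^{-\epsilon t}\|\tilde f_1\|_{C^k}\|\tilde f_2\|_{C^k})$. For Hölder functions, mollify at scale $e^{-\epsilon t/(4k)}$.

It remains to identify $c_*$. The limit just proved and the Cauchy–Schwarz inequality give $c_*m_\phi(f)^2\le\|f\|_2^2$ for real test functions. Hence $m_\phi$ is finite, and the limit extends to $L^2(m_\phi)$ by density. Taking $f_1=f_2=1$ gives $c_*=c_\phi$. ∎

## 10. Proof of Corollary D

By (Q3), Theorems A–C apply at every point of $\mathcal M=\partial\mathcal Q$. Let $v\in\operatorname{int}\mathcal L$. By concavity, some $\phi\in\mathcal Q$ satisfies $\phi(v)=\psi_\Gamma(v)$. This $\phi$ minimizes $\psi\mapsto\psi(v)$ on $\mathcal Q$. So $\phi\in\mathcal M$, and $T_\phi\mathcal M$ annihilates $v$. Hence $v$ is a positive multiple of the vector $u$ of $\phi$. This proves (1) and (2).

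For (3), let $\phi\in\mathcal Q$ have the least dual norm, and put $\delta=\|\phi\|$. Then $\phi\in\mathcal M$ and $T_\phi\mathcal M\perp\phi$. So $u\perp V_0$ and $\|u\|=1/\delta$.

Put $t=\delta T$, and write $\kappa(\gamma)=(t-s_\gamma)u+\sqrt t\,w_\gamma$ with $w_\gamma\in V_0$. The condition $\|\kappa(\gamma)\|\le T$ becomes
$$\delta^2\|w_\gamma\|^2\le2s_\gamma-s_\gamma^2/t.$$

Integrating Theorem C(2) in $w$ shows that $e^{-t}$ times the counting measure of the points $(s_\gamma,w_\gamma)$ converges vaguely to $c_\phi e^{-s}\mathcal N(w)\,ds\,dw$. The part of the region above with $s\le R$ is bounded, uniformly in $t$. By Theorem C(1), the points with $s_\gamma>R$ have total mass $O(e^{-R})$. Therefore
$$\lim_{T\to\infty}e^{-\delta T}\,\#\{\gamma:\|\kappa(\gamma)\|\le T\}=c_\phi\int_{V_0}e^{-\delta^2\|w\|^2/2}\,\mathcal N(w)\,dw.\qquad∎$$

## References

- [BCKM] H. Bray, R. Canary, L.-Y. Kao, G. Martone, *Counting, equidistribution and entropy gaps at infinity with applications to cusped Hitchin representations*, J. Reine Angew. Math. (2022).
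- [BCZZ] P.-L. Blayac, R. Canary, F. Zhu, A. Zimmer, *Counting, mixing and equidistribution for GPS systems with applications to relatively Anosov groups*, arXiv:2404.09718.
- [BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.
- [CIV] M. Campanino, D. Ioffe, Y. Velenik, *Ornstein–Zernike theory for finite range Ising models above $T_c$*, Probab. Theory Related Fields (2003).
- [CS1] M. Chow, P. Sarkar, *Local mixing of one-parameter diagonal flows on Anosov homogeneous spaces*, IMRN (2023).
- [CS2] M. Chow, P. Sarkar, *Exponential prime orbit theorems for Anosov subgroups*, arXiv:2408.11274.
- [CZZ1] R. Canary, T. Zhang, A. Zimmer, *Patterson–Sullivan measures for transverse subgroups*, J. Mod. Dyn. (2024).
- [CZZ2] R. Canary, T. Zhang, A. Zimmer, *Patterson–Sullivan measures for relatively Anosov groups*, Math. Ann. 392 (2025).
- [CZZZ] R. Canary, T. Zhang, F. Zhu, A. Zimmer, preprint on orbital counting for relatively Anosov groups (2026), as cited in [ELO, KOP].
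- [DMS] B. Delarue, D. Monclair, A. Sanders, *Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing* (2024).
- [Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. (1998).
- [ELO] S. Edwards, M. Lee, H. Oh, *Local limit theorems and counting for transverse subgroups*, arXiv:2611.20668.
- [GLW] Y. Guedes Bonthonneau, T. Lefeuvre, T. Weich, *The spectrum of Anosov representations*, arXiv:2603.24519.
- [HH] H. Hennion, L. Hervé, *Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness*, Lecture Notes in Math. 1766, 2001.
- [Kh] O. Khalil, *Exponential mixing via additive combinatorics* (2023).
- [KO] D. M. Kim, H. Oh, *Relatively Anosov groups: finiteness, measure of maximal entropy, and reparameterization* (2025).
- [KOP] D. M. Kim, H. Oh, W. Pan, *Higher-rank local mixing for cusped positive representations*, arXiv:2610.12254.
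- [KOW] D. M. Kim, H. Oh, Y. Wang, *Properly discontinuous actions, growth indicators, and conformal measures for transverse subgroups*, Math. Ann. (2025).
- [KOZ] D. M. Kim, H. Oh, A. Zimmer, *Strict concavity of the growth indicator function for relatively Anosov groups*, arXiv:2607.13760.
- [La] S. Lalley, *Regenerative representation for one-dimensional Gibbs states*, Ann. Probab. (1986).
- [Li] J. Li, *Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups*, Ann. Sci. Éc. Norm. Supér. (2022).
- [LP] J. Li, W. Pan, *Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps*, Invent. Math. (2023).
- [LPS] J. Li, W. Pan, P. Sarkar, *Exponential mixing of frame flows for geometrically finite hyperbolic manifolds* (2023).
- [PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. (2017).
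- [Q] J.-F. Quint, *Divergence exponentielle des sous-groupes discrets en rang supérieur*, Comment. Math. Helv. (2002).
- [RL] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems (2007).
- [Ro] T. Roblin, *Ergodicité et équidistribution en courbure négative*, Mém. Soc. Math. Fr. (2003).
- [RW] E. Reyes, T. Wang, *Regularity of Manhattan manifolds and exact dimensionality for relatively Anosov groups*, arXiv:2607.13730.
- [Sa1] A. Sambarino, *Hyperconvex representations and exponential growth*, Ergodic Theory Dynam. Systems (2014).
- [Sa2] A. Sambarino, *The orbital counting problem for hyperconvex representations*, Ann. Inst. Fourier (2015).
- [Sk] A. Skenderi, *Free semigroups of large critical exponent*, arXiv:2502.02003.
- [St] L. Stoyanov, *Spectra of Ruelle transfer operators for Axiom A flows*, Nonlinearity (2011).
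- [We] R. Wen, *Finiteness of Bowen–Margulis–Sullivan measure for Gromov–Patterson–Sullivan systems*, arXiv:2604.03982.
- [Ya] W. Yang, *Statistically convex-cocompact actions of groups with contracting elements*, arXiv:1612.03648.
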